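\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\bw}{bw}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\start}{start}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Clear}{\textsf{Clear}}
\newcommand{\Delay}{\textsf{Delay}}
\newcommand{\one}{\mathbf{1}}

\title{Tight Local Density Bounds for the Bandwidth of Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The bandwidth problem asks for an ordering of the vertices of a graph that minimizes the length of the longest edge. The standard lower bound on the optimum is the local density $D$, which measures how fast balls grow. Chv\'atalov\'a, and Chung and Seymour, constructed $n$-vertex trees of bandwidth $\Omega(D\log n)$. Gupta (SODA 2000) proved that every tree has bandwidth $O(D\log^{2.5}n)$, and so obtained an $O(\log^{2.5}n)$-approximation for trees. We close the gap between these bounds: every tree has bandwidth $O(D\log n)$, and such an ordering can be found in expected polynomial time. This gives an $O(\log n)$-approximation for the bandwidth of trees and of chordal graphs. The proof follows an idea of Naor, Umboh and Williamson from online tree augmentation. We combine a heavy path decomposition with a refined guarantee for single paths, so that two logarithmic losses add instead of multiplying.
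\end{abstract}

\section{Introduction}
In the \emph{bandwidth problem}, the input is a connected graph $G=(V,E)$ with $n\ge2$ vertices. A \emph{layout} is a bijection $\pi:V\to\{1,\dots,n\}$, and its bandwidth is $\max_{uv\in E}|\pi(u)-\pi(v)|$. The goal is to find a layout of minimum bandwidth. We denote this minimum by $\bw(G)$.

The problem is hard already on trees. It is NP-hard on trees of maximum degree three~\cite{GGJK78}. It is NP-hard to approximate within any constant factor even on \emph{caterpillars}, the trees whose vertices of degree at least three all lie on one path~\cite{DFU11}.

Much of the work on approximation rests on one lower bound. Let $B(v,r)$ be the set of vertices within distance $r$ of $v$. The \emph{local density} of $G$ is
\[
D(G)=\max_{v\in V,\ r\in\{1,2,\dots\}}\frac{|B(v,r)|-1}{2r}.
\]
A layout of bandwidth $b$ puts all of $B(v,r)$ within $rb$ positions of $v$, so $\bw(G)\ge D(G)$. How far apart can the two sides be? Chv\'atalov\'a~\cite{Chv80} and Chung and Seymour~\cite{CS89} gave trees with bounded local density and bandwidth $\Omega(\log n)$. Feige~\cite{Fei00} proved that the ratio $\bw(G)/D(G)$ is always polylogarithmic, and the bound for general graphs was later sharpened to $O(\log^{3.5}n)$~\cite{KLMN05}.

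For trees, Gupta~\cite{Gup01} proved that the ratio is $O(\log^{2.5}n)$. His algorithm decomposes the tree into paths, stretches each path by a random factor, and sorts the vertices by distance from the root. To our knowledge, $O(\log^{2.5}n)$ has remained the best bound for trees, both on this ratio and on the approximation factor achievable in polynomial time. Logarithmic bounds were known for special trees. For caterpillars, Haralambides, Makedon and Monien~\cite{HMM91} obtained $O(\log n)$, and Feige and Talwar~\cite{FT09} determined that the worst ratio is $\Theta(\log n/\log\log n)$. The worst ratio for arbitrary trees was left open.

\subsection{Our Results}
We show that the worst ratio between the bandwidth and the local density of an $n$-vertex tree is $\Theta(\log n)$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given an $n$-vertex tree $T$, runs in expected polynomial time and returns a layout of bandwidth $O(D(T)\log n)$. In particular, it is an $O(\log n)$-approximation algorithm for the bandwidth of trees.
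\end{theorem}

\noindent By the examples of~\cite{Chv80,CS89}, the bound $O(D(T)\log n)$ is tight up to a constant factor. Section~\ref{sec:lb} gives a short proof of this known fact. Thus no analysis that compares a layout only with the local density can give a better factor on trees.

Gupta's $O(\log^{2.5}n)$ bound also covers chordal graphs. Our improvement extends to them as well.

\begin{corollary}\label{cor:chordal}
For a connected $n$-vertex chordal graph $G$, a layout of bandwidth $O(D(G)\log n)$ can be found in expected polynomial time.
\end{corollary}

\noindent We do not settle whether $\bw(G)=O(D(G)\log n)$ holds for all graphs. We have not tried to optimize the constants, which are very large.

\subsection{Our Techniques}
It is convenient to view a layout as a schedule. We give each vertex a time, so that adjacent vertices get times that differ by at most $1$. The aim is to have only $O(D\log n)$ vertices in each unit of time.

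Our starting point is the online tree augmentation algorithm of Naor, Umboh and Williamson~\cite{NUW19}. There, a heavy path decomposition loses one factor of $\log n$ and the problem on a single path loses another. They observe that a path in the tree meets all but at most one of the heavy paths in a \emph{rooted} piece, that is, a prefix. They then prove a refined guarantee for paths that loses only a constant on rooted pieces, and the two logarithms add. We use no theorem of~\cite{NUW19}, but our proof follows this plan. It has two ingredients.

\begin{enumerate}
\item {\bf Reduction to waves.} Listing the vertices in the order of a centroid decomposition spreads them perfectly, but leaves some edges very long. To repair this, we send a \emph{wave} out of each centroid. The wave schedules the vertices near the centroid at a steady pace until the list catches up. Only $O(\log n)$ waves are active at any time. However, a wave is itself a layout problem and may need $\Omega(D\log n)$ vertices in a unit of time. Treating waves as black boxes therefore gives only $O(D\log^2n)$ in the worst case. Instead, we let a wave hand its dense parts back to the list as \emph{jobs}. We require that the rate of work it creates at any given time has an exponential tail at scale $O(D)$. The $O(\log n)$ active waves and the union bound over all times then cost $O(D\log n)$ together.

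\item {\bf Shortening rooted prefixes.} To build such a wave, we use that the path from the centroid to a vertex is a sequence of prefixes of heavy paths. We shorten every prefix, by amounts that decrease geometrically along the way. This speeds up the wave by only a constant factor. It also collapses the top of each light subtree onto the path above it, so that the tree falls apart into path instances. A vertex lies below up to $\log n$ heavy paths, but on average it belongs to only $O(1)$ of these instances. For a single path we prove a guarantee that is linear in the size of the instance, with no logarithmic loss. Small random shifts then combine the paths at a constant total loss.
\end{enumerate}

Several tools in the proof are classical. Randomizing each path of a decomposition separately is due, in this context, to Gupta~\cite{Gup01}. Random delays for reducing congestion go back to Leighton, Maggs and Rao~\cite{LMR94}. Our choice of where to cut is a shifting argument in the style of Hochbaum and Maass~\cite{HM85}. The path algorithm uses a Calder\'on--Zygmund stopping rule, and Lemma~\ref{lem:JN} is a version of the John--Nirenberg inequality~\cite{JN61}.

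\subsection{Other Related Work}
Rao~\cite{Rao99} proved $\bw(G)=O(D(G)\log^3n)$ for planar graphs. For general graphs, semidefinite programming gives an $O(\log^3n\,(\log\log n)^{1/4})$-approximation~\cite{DV01,Lee09}. Dregi and Lokshtanov~\cite{DL14} find, for a tree of bandwidth $b$, a layout of bandwidth $b^{O(b)}$. For recent progress on the related parameters cutwidth and pathwidth, see Anand~\cite{Ana26} and Bonnet~\cite{Bon26}.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} introduces schedules and jobs. Section~\ref{sec:reduction} states the guarantee that we need from waves and derives our results from it. Section~\ref{sec:wave} constructs the waves, and Section~\ref{sec:lb} contains the lower bound.

\section{Preliminaries}\label{sec:prelim}
Fix a tree $T=(V,E)$ with $n\ge2$ vertices and local density $D$. Note that $D\ge1/2$. Logarithms are in base $2$ unless written $\ln$. We use the constants
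\[
\theta=10^{-5},\qquad \Lambda=10^{10},
\]
and write $\mu(U)=|U|/(\Lambda D)$ for a set $U\subseteq V$.

\paragraph*{Lipschitz functions.} A real function $f$ on $U\subseteq V$ is \emph{Lipschitz} if $|f(u)-f(v)|\le1$ for every edge $uv$ with $u,v\in U$. Its \emph{load} is the maximum, over integers $t$, of the number of vertices $v$ with $\lceil f(v)\rceil=t$. If $f$ is Lipschitz on $V$ and has load $L$, then sorting the vertices by $f$ gives a layout of bandwidth at most $2L$.

We will glue partial functions by taking pointwise maxima and minima. At each vertex, the maximum or minimum is taken over the functions defined there.

\begin{lemma}[Gluing]\label{lem:glue}
Let $f_i$ be Lipschitz on $U_i$ for each $i$, and let $U=\bigcup_iU_i$.
\begin{enumerate}
\item $f=\max_if_i$ is Lipschitz on $U$ if $f_i(u)\le f(v)+1$ for all $i$ and all edges $uv$ with $u\in U_i$, $v\in U\setminus U_i$.
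\item $f=\min_if_i$ is Lipschitz on $U$ if $f(v)\le f_i(u)+1$ for all such $i$ and $uv$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, take an edge $uv$ in $U$ and an index $i$ with $f(u)=f_i(u)$. If $v\in U_i$, then $f(u)\le f_i(v)+1\le f(v)+1$. Otherwise $f(u)\le f(v)+1$ by assumption. The second part follows by negating all the functions.
\end{proof}

\paragraph*{Jobs.} A job is a request to schedule a set of vertices in a window of time. Different jobs may share vertices.

\begin{definition}[Jobs and Services]
A \emph{job} is a pair $(U,W)$, where $U\subseteq V$ is connected and $W$ is a half-open interval, called the \emph{window}. There are two kinds.
\begin{itemize}
\item A \emph{fixed job at time $x$} has $W=[x,x+1)$. Its only \emph{service} is the constant function $x$ on $U$.
\item A \emph{free job} has $|W|\ge12$ and $\mu(U)\le|W|/6$. Its services are the Lipschitz functions $U\to W$.
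\end{itemize}
The \emph{rate} of a family $\J$ of jobs at time $t$ is
\[
r_\J(t)=\sum_{(U,W)\in\J:\ t\in W}\frac{\mu(U)}{|W|}.
\]
\end{definition}

Suppose that a service is given for every job of $\J$. A function $f$ is \emph{drawn from} these services if, for each $v$ in its domain, $f(v)$ is the value at $v$ of one of them. We say that $\J$ \emph{supports} a function with certain properties if, for every choice of services, we can compute in polynomial time a Lipschitz function that is drawn from them and has these properties. \emph{Translating} $\J$ by $x$ means adding $x$ to all its windows. This adds $x$ to the supported functions.

\paragraph*{Random translations.} Let $\eta=4^{-\lceil\log n\rceil-1}$. All endpoints of windows will be multiples of $\eta$. By a uniform point of an interval $[x,x+b)$, whose endpoints are multiples of $\eta$, we mean a uniformly random multiple of $\eta$ in it. For a random family $\J$, define
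\[
Z_\J(t)=\E\,e^{\theta r_\J(t)},\qquad I(\J)=\int_{\mathbb R}\bigl(Z_\J(t)-1\bigr)\,dt.
\]
The function $Z_\J$ is at least $1$ and is constant on each interval $[q\eta,(q+1)\eta)$. For a union of independent families, these functions multiply. Let $\J'$ be $\J$ translated by plus or minus an independent uniform point of an interval of length $b$. Then $Z_{\J'}$ is an average of translates of $Z_\J$, so
\begin{equation}\label{eq:avg}
I(\J')=I(\J)\qquad\text{and}\qquad Z_{\J'}(t)\le1+I(\J)/b\quad\text{for all }t.
\end{equation}

\section{Refined Guarantee for Waves}\label{sec:reduction}
A wave starts at a vertex $c$ at time $0$ and does not get far from $c$ before time $R$. It is described by jobs whose windows are shorter than $R$.

\begin{definition}[Light Wave]\label{def:wave}
Let $C\subseteq V$ be connected, let $c\in C$, and let $R$ be a positive multiple of $3$. A \emph{wave} for $(C,c,R)$ is a family of jobs with the following properties.
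\begin{enumerate}
\item It supports a function $f\ge0$ on $C\cap B(c,51R)$ such that $f(c)=0$, and $f(v)\ge R$ whenever $\dist(c,v)=51R$.
\item All windows lie in $[-60R,60R]$, and the windows of free jobs have length at most $R/6$.
\end{enumerate}
A random wave is \emph{light} if, after translation by minus an independent uniform point of an interval of length $R/3$, it satisfies $\E\,e^{\theta r(t)}\le e^{2\theta}$ for every $t$, where $r$ is its rate.
\end{definition}

\begin{lemma}\label{lem:reduction}
Suppose that a light wave for any $(C,c,R)$ can be sampled in expected polynomial time. Then a Lipschitz function on $V$ of load $O(D\log n)$ can be found in expected polynomial time.
\end{lemma}

\begin{proof}
Let $\Delta$ be the least power of two with $\Delta\ge n$. Set
\[
N=4400\log\Delta,\qquad \Gamma=1+2N+\theta^{-1}\ln(4000\Delta),\qquad \beta=\lceil12\Lambda D\Gamma\rceil+1 .
\]
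Then $\beta=O(D\log n)$. A \emph{$\delta$-slot}, for a power of two $\delta\le\Delta$, is an interval $[q\delta,(q+1)\delta)\subseteq[-1000\Delta,1000\Delta)$ with $q$ an integer.

Initially there is one free job, $(V,[0,6\Delta))$. When a free job $(U,W)$ is created, let $\delta$ be the largest power of two with $6\delta\le|W|$. Then $\delta\ge2$ and $|W|<12\delta$. We give the job a $\delta$-slot $[x,x+\delta)$ such that $[x-4\delta,x+\delta)\subseteq W$. Note that $|U|<2\Lambda D\delta\le\beta\delta$.

\paragraph*{The algorithm.} We maintain a list of \emph{cells}, partitioned into contiguous \emph{blocks}. A block is either a single dummy cell, or a connected subset of the vertices of some free job, with one cell for each vertex. The algorithm runs in stages $\delta=\Delta,\Delta/2,\dots,1$. In stage $\delta$, the list is also partitioned into contiguous \emph{segments}, one for each $\delta$-slot, in the order of the slots. A block may straddle two segments. Initially each $\Delta$-slot has $2\beta\Delta$ dummy cells.

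The invariant is that, at the start of stage $\delta$, every block has at most $\beta\delta$ cells and every segment has at least $2\beta\delta$ cells. In particular, every segment contains two consecutive cells from different blocks. Stage $\delta$ has four steps.
\begin{enumerate}
\item For each $\delta$-slot, take the free jobs that were given this slot. Insert them, one block per job, between two blocks inside the slot's segment. For a non-dummy block $C$, let $\start(C)$ be the left endpoint of the slot whose segment contains the first cell of $C$.
\item If $\delta=1$, call all non-dummy blocks \emph{final} and stop.
\item Call each non-dummy block $C$ with $|C|>\beta\delta/2$ a \emph{task} of this stage, and process it as follows. Choose a centroid $c$ of $C$, so that each component of $C-c$ has at most $|C|/2$ vertices. Reuse the cells of $C$ for one dummy cell and for the components of $C-c$, which become blocks. Sample a light wave for $(C,c,6\delta)$ and translate it by
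\[
t_C=\start(C)-\xi,\qquad\text{where $\xi$ is uniform in }[2\delta,4\delta).
\]
The jobs of this wave are now created.
\item If the jobs created so far have total rate more than $\Gamma$ at some integer time, \emph{abort}. Otherwise split each segment into two parts whose sizes differ by at most one, and give them to the two halves of its slot.
\end{enumerate}
The invariant is clearly preserved. For a task or a final block $C$, the value $\start(C)$ will always refer to the stage in which it is a task or is final.

Free jobs created in stage $\delta$ have windows of length at most $\delta$, so they are inserted in later stages. The windows of the wave of $C$ lie within distance $364\delta$ of $\start(C)$. A cell never leaves its slot, so the start of a block lies in the slot of its job. Summing over the stages, all windows lie within distance $728\Delta$ of $[0,6\Delta)$. Hence the slots that we need exist.

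\paragraph*{Segments are short.} Consider the segment of a $\delta$-slot $S$ after Step~1, and let $t$ be the left endpoint of $S$. Unwinding the halvings, its number of cells divided by $\delta$ is at most
\[
2\beta+1+\sum_{(U,W)}\frac{|U|}{\text{length of the slot of }(U,W)} .
\]
Here the sum is over the free jobs whose slot contains $S$, and the term $1$ bounds the rounding errors. Each summand is at most $12|U|/|W|$, and each of these windows contains the integer $t$. As we have not aborted, the sum is at most $12\Lambda D\Gamma\le\beta-1$. So every segment has at most $3\beta\delta$ cells.

\paragraph*{Aborting is unlikely.} Fix an integer $t$. Call a task $C$ of stage $\delta$ \emph{relevant} if $|\start(C)-t|\le364\delta$. Only the waves of relevant tasks contribute to the rate at $t$. A task has more than $\beta\delta/2$ cells, so at most $6$ tasks have their first cell in a given segment. Hence every run has at most $729\cdot6\log\Delta\le N$ relevant tasks.

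Whether a task is relevant is known before its wave and its $\xi$ are sampled. Given the past, the rate $r$ of that wave satisfies $\E\,e^{\theta r(t)}\le e^{2\theta}$, by lightness. Therefore
\[
\exp\bigl(\theta\cdot(\text{total rate at $t$ so far})-2\theta\cdot(\text{number of relevant tasks so far})\bigr)
\]
is a supermartingale. Its initial value is at most $e^\theta$. By Markov's inequality, the final rate at $t$ exceeds $\Gamma$ with probability at most $1/(4000\Delta)$. Only $2000\Delta$ integers can have positive rate, so we abort with probability at most $1/2$. We repeat the algorithm until it does not abort. Each run takes expected polynomial time, because the list has polynomial length.

\paragraph*{Serving the jobs.} We construct a service for each free job, in order of increasing slot length. Fix a free job $(U,W)$ with slot $[x,x+\delta_0)$. In the rest of this paragraph and the next two, tasks and final blocks are those that arise from this job. They form a laminar family of subsets of $U$. The free jobs in the wave of a task $C$ have slots shorter than $\delta_0$, so they already have services. Let $f_C$ be the function that this translated wave supports. For a final block $C$, let $f_C$ be the constant $\start(C)$ on $C$, and put $t_C=\start(C)$. Define $g=\min_Cf_C$.

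Let $C$ be a task of stage $\delta$. Its cells lie in at most two consecutive segments. So every task or final block $C'\subseteq C$ satisfies
\[
\start(C)\le\start(C')<\start(C)+2\delta .
\]
If $C'$ comes from a later stage, then $t_{C'}\ge\start(C')-2\delta\ge t_C$. Each vertex $v\in U$ is the centroid of a task $C'$ or lies in a final block $C'$. In both cases $g(v)$ is defined and $g(v)\le t_{C'}\le\start(C')$. It follows that $g(v)<\start(C)+2\delta$ for all $v\in C$, and that $g<x+\delta_0$ on $U$. Also $f_C\ge t_C\ge x-4\delta_0$ for every $C$. Thus $g$ maps $U$ into $W$.

To see that $g$ is Lipschitz, we apply Lemma~\ref{lem:glue}. Take an edge $uv$ in $U$ such that $f_C$ is defined at $u$ but not at $v$. If $v\in C$, then $C$ is a task, say of stage $\delta$, and $u$ is at distance exactly $51\cdot 6\delta$ from its centroid. Hence
\[
f_C(u)\ge t_C+6\delta\ge\start(C)+2\delta>g(v).
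\]
If $v\notin C$, then $v$ is the centroid of an earlier task $C''\supset C$, and $g(v)\le t_{C''}\le t_C\le f_C(u)$. So $g$ is a service for $(U,W)$.

\paragraph*{The load.} Let $f$ be the service of the initial job. By induction on the slot length, every value of every service at a vertex $v$ is either the time of a fixed job containing $v$, or the start of a final block containing $v$. Fix an integer $t$. The fixed jobs whose time rounds up to $t$ are those whose window contains $t$, and they have at most $\Lambda D\Gamma\le\beta$ vertices in total. The final blocks with start $t$ have at most $3\beta+\beta$ vertices in total. So $f$ has load at most $5\beta$.
\end{proof}

Section~\ref{sec:wave} shows how to sample light waves (Lemma~\ref{lem:light}). With Lemma~\ref{lem:reduction}, this proves Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:chordal}]
Brandst\"adt, Chepoi and Dragan~\cite{BCD99} showed how to compute, for a connected chordal graph $G$, a spanning tree $T$ of the square of $G$ such that $\dist_T(u,v)\le\dist_G(u,v)+2$ for all $u,v$. A ball of radius $r$ in $T$ lies in a ball of radius $2r$ in $G$, so $D(T)\le2D(G)$. The ends of an edge of $G$ are at distance at most $3$ in $T$. Hence a layout of $T$ of bandwidth $b$ is a layout of $G$ of bandwidth at most $3b$. Now apply Theorem~\ref{thm:main} to $T$.
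\end{proof}

\section{An Algorithm for Light Waves}\label{sec:wave}
Section~\ref{sec:combs} defines the path instances, which we call combs. Section~\ref{sec:prefix} splits a tree into combs by shortening rooted prefixes. Sections~\ref{sec:alg} and~\ref{sec:analysis} give the algorithm and its analysis.

\subsection{Combs}\label{sec:combs}
\begin{definition}[Combs]
A \emph{comb} is a pair $(U,P)$, where $U\subseteq V$ is connected and $P\subseteq U$ is a path, called the \emph{spine}, whose vertices are indexed in order by consecutive integers. For $v\in U$, let $\tau(v)$ be the index of the spine vertex nearest to $v$. The sets $\tau^{-1}(i)$ are the \emph{teeth}. A function $f$ is \emph{pinned} if $f\ge\tau$ on its domain and $f=\tau$ on $P$.
\end{definition}

For a set $J$ of integers, write $U[J]=\tau^{-1}(J)$. For a positive integer $R$, write
\[
U^R=\{v\in U:\dist(v,P)\le51R\}.
\]
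If $P$ has at most $R$ vertices, then $U^R$ lies in a ball of radius $52R$. Hence
\begin{equation}\label{eq:ball}
|U^R|\le1+104DR\le106DR .
\end{equation}
This is the only way in which we use the local density.

\subsection{Shortening Rooted Prefixes}\label{sec:prefix}
Fix a comb $(U,P)$ whose indices lie in $[a,a+R)$. Let $X=U^R$, rooted at the first vertex of $P$. Partition each component of $X-P$ into heavy paths~\cite{ST83}: the path through a vertex continues to a child with the largest number of descendants. In this section, a \emph{path} means one of these heavy paths or $P$ itself.

The \emph{parent} of a path $Q\ne P$ is the path that contains the parent of the top vertex of $Q$. The path $P$ has \emph{level} $0$, and every other path has level one more than its parent. Let $X_Q$ consist of the top vertex of $Q$ and all its descendants. If $Q$ has level $j$, then $|X_Q|\le2^{1-j}|X|$. So $j\le1+\log n$, and by~\eqref{eq:ball},
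\begin{equation}\label{eq:size}
\mu(X_Q)\le212\cdot2^{-j}R/\Lambda .
\end{equation}

Let $v$ lie on a path of level $k$. The route from the root to $v$ consists of prefixes of paths $Q_0=P,Q_1,\dots,Q_k$. We denote the last vertices of these prefixes by $v_0,v_1,\dots,v_k=v$.

Put $b_j=(3/4)^jR$, so that $\sum_{i>j}b_i=3b_j$. Each path $Q$ of level $j\ge1$ gets a deterministic \emph{cut} $h_Q\ge0$, chosen below, and a random \emph{jitter} $s_Q\in[0,b_j)$. The \emph{nominal} and \emph{actual} times of $v$ are
\[
\nu(v)=\tau(v)+\dist(v,P)-\sum_{i=1}^kh_{Q_i},\qquad \lambda(v)=\nu(v)-\sum_{i=1}^ks_{Q_i}.
\]
Both increase by exactly $1$ with each step down a path. For $i<i'$ we have
\begin{equation}\label{eq:jitter}
\nu(v_{i'})-\nu(v_i)-3b_i\ \le\ \lambda(v_{i'})-\lambda(v_i)\ \le\ \nu(v_{i'})-\nu(v_i).
\end{equation}
The function $\lambda$ may drop sharply on entering a new path, so we work with its running maximum
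\[
\varphi(v)=\max_i\lambda(v_i).
\]
The index attaining this maximum depends on the jitters. The next definition lists, deterministically, all the indices that might attain it. We say that $v$ is \emph{assigned} to $v_i$ if
\begin{itemize}
\item[(A1)] $\nu(v_{i'})\le\nu(v_i)$ for all $i'<i$, and
\item[(A2)] $\nu(v_{i'})\le\nu(v_i)+4b_i$ for all $i'>i$.
\end{itemize}
Let $Y_Q\subseteq X_Q$ be the set of vertices assigned to a vertex of $Q$. We first choose the cuts so that these sets overlap little.

\begin{lemma}\label{lem:cuts}
We can compute cuts, all multiples of $\eta$, such that
\begin{enumerate}
\item $\sum_{i=1}^k(h_{Q_i}+s_{Q_i})\le50R$ for every vertex $v$ and all values of the jitters, and
\item $\sum_{Q'\subseteq X_Q}|Y_{Q'}|\le7|X_Q|$ for every path $Q$, where the sum is over paths $Q'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ have level $j\ge1$. For $v\in X_Q$, define
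\[
x_Q(v)=h_Q+\max_{i\ge j}\nu(v_i)-\nu(v_{j-1}).
\]
The term $h_Q$ cancels, so $x_Q(v)$ depends only on the cuts of levels greater than $j$. Say that $v$ is \emph{contested at $Q$} if $h_Q\le x_Q(v)\le h_Q+4b_{j-1}$.

We choose the cuts in order of decreasing level. The candidates for $h_Q$ are the numbers $5qb_{j-1}$ for integers $0\le q<(7/6)^j$. Different candidates make disjoint sets of vertices contested. So we can pick one for which at most $(6/7)^j|X_Q|$ vertices are contested at $Q$. Then $h_Q\le\frac{20}{3}(7/8)^jR$. These bounds sum to $140R/3$ over $j\ge1$, and the jitters sum to at most $3R$. This proves the first part.

Suppose that $v$ is assigned to $v_i$ and also to some $v_{i'}$ with $i'>i$. By (A1) for $v_{i'}$ and (A2) for $v_i$,
\[
0\le\max_{i''>i}\nu(v_{i''})-\nu(v_i)\le4b_i .
\]
This says that $v$ is contested at $Q_{i+1}$. Hence a vertex $v\in X_Q$ contributes to the sum in the second part at most one plus the number of paths in $X_Q$ at which it is contested. The sets $X_{Q'}$ of any one level are disjoint. So the sum is at most $|X_Q|\bigl(1+\sum_{j\ge1}(6/7)^j\bigr)=7|X_Q|$.
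\end{proof}

\begin{lemma}\label{lem:structure}
The following hold for all values of the jitters.
\begin{enumerate}
\item\label{s:phi} The function $\varphi$ is Lipschitz and pinned, and $\varphi(v)\ge\tau(v)+\dist(v,P)-50R$.
\item\label{s:max} If $\varphi(v)=\lambda(v_i)$, then $v$ is assigned to $v_i$.
\item\label{s:comb} If $Y_Q$ is nonempty, it is a comb whose spine $Q\cap Y_Q$ is a final segment of $Q$. The tooth of a spine vertex $u$ is the set of vertices assigned to $u$, and $a-3R\le\lambda(u)\le a+52R$. The spine of $Y_P$ is all of $P$.
\item\label{s:exit} Let $Q$ have level $j$, let $v$ be assigned to $u\in Q$, and let $v'\in X\setminus Y_Q$ be a child of $v$. Then $\varphi(v')>\lambda(u)+b_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(\ref{s:phi}) If $v'$ is a child of $v$, then $\varphi(v')=\max\{\varphi(v),\lambda(v')\}$ and $\lambda(v')\le\lambda(v)+1\le\varphi(v)+1$. So $\varphi$ is Lipschitz. It is pinned because $\lambda(v_0)=\tau(v)$. The lower bound follows from $\varphi(v)\ge\lambda(v)$ and Lemma~\ref{lem:cuts}.

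(\ref{s:max}) For $i'<i$, inequality~\eqref{eq:jitter} gives $\nu(v_i)-\nu(v_{i'})\ge\lambda(v_i)-\lambda(v_{i'})\ge0$. For $i'>i$, it gives $\nu(v_{i'})-\nu(v_i)\le3b_i$.

(\ref{s:comb}) Let $Q$ have level $j$. The vertices $v_0,\dots,v_{j-1}$ are the same for all $v\in X_Q$. So (A1) for the index $j$ is a condition on $u=v_j$ alone. Since $\nu$ increases along $Q$, it holds on a final segment of $Q$. For $Q=P$ it holds vacuously. Each $u$ in this segment is assigned to itself. If $v\ne u$ is assigned to $u$, then so is the parent of $v$, because passing to the parent does not increase any left side in (A2). This proves the comb structure. Finally, (A1) gives $\nu(u)\ge\tau(u)$, and so $\tau(u)-3R\le\lambda(u)\le\tau(u)+51R$.

(\ref{s:exit}) By (\ref{s:comb}), $v'$ is not on $Q$, so $v'_j=u$. As $v'$ is not assigned to $u$, condition (A2) fails for some $i'>j$. By~\eqref{eq:jitter}, $\lambda(v'_{i'})-\lambda(u)>4b_j-3b_j$.
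\end{proof}

\subsection{Algorithm}\label{sec:alg}
The algorithm consists of two procedures that call each other. Each outputs a family of jobs.

The procedure $\Clear$ schedules a whole comb close to the times of its spine. A \emph{dyadic interval} is a set of integers $J=\{a,\dots,a+\delta-1\}$, where $\delta\ge1$ is a power of two that divides $a$. It may extend beyond the indices of the spine. We call $J$ \emph{dense} if $\mu(U[J])>\delta$. Teeth outside the dense intervals are small and are scheduled at once. Each maximal dense interval becomes a free job with a slightly later window.

While that job waits, the vertices near the spine still have to be scheduled. This is the role of $\Delay$, which splits their neighborhood into combs as in Section~\ref{sec:prefix} and clears each comb.

\begin{algorithm}[ht]
\caption{$\Clear(U,P)$}
\begin{algorithmic}[1]
\FOR{each maximal dense interval $J=\{a,\dots,a+\delta-1\}$}
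\STATE Output the free job $(U[J],\,[a+\delta,a+13\delta))$
\STATE Output the jobs of $\Delay(U[J],\,P\cap U[J],\,a,\,13\delta)$
\ENDFOR
\FOR{each index $i$ of $P$ that lies in no dense interval}
\STATE Output the fixed job on $U[\{i\}]$ at time $i$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\Delay(U,P,a,R)$, for a comb whose indices lie in $[a,a+R)$}
\begin{algorithmic}[1]
\STATE Compute the paths of $X=U^R$, the cuts of Lemma~\ref{lem:cuts}, and the sets $Y_Q$
\STATE For each path $Q$ of level $j\ge1$, draw $s_Q$ uniformly and independently from $[0,b_j)$
\STATE Output the jobs of $\Clear(Y_P,P)$, keeping the indices of $P$
\FOR{each path $Q\ne P$ with $Y_Q\ne\emptyset$}
\STATE Index $Q\cap Y_Q$ by $0,1,\dots$ from its top vertex $u$
\STATE\label{line:off} Output the jobs of $\Clear(Y_Q,Q\cap Y_Q)$, translated by $\lambda(u)$
\ENDFOR
\end{algorithmic}
\end{algorithm}

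All recursive calls use fresh randomness. The jobs output in line~\ref{line:off} of $\Delay$ are its \emph{off-spine} jobs.

We record some immediate facts about $\Clear(U,P)$. The maximal dense intervals are disjoint, and their total length is at most $\mu(U)$. If $J$ is one of them and has length $\delta$, then the dyadic interval of length $2\delta$ containing $J$ is not dense. So $\mu(U[J])\le2\delta$, and the free job for $J$ is a valid free job. By~\eqref{eq:ball} and Lemma~\ref{lem:cuts}, the combs in the call to $\Delay$ for $J$ satisfy
\begin{equation}\label{eq:shrink}
\sum_Q\mu(Y_Q)\le\frac{7\cdot106\cdot13\,\delta}{\Lambda}\le\frac\delta2 .
\end{equation}
Thus the combs one level further down the recursion have total size at most $|U|/2$. In particular, both procedures run in expected polynomial time. For $J=\{a,\dots,a+\delta-1\}$, we write
\[
J^*=[a-780\delta,\ a+780\delta].
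\]

\subsection{Analysis of Algorithm}\label{sec:analysis}
We first show that the jobs support the right functions (Lemma~\ref{lem:support}). We then bound their rates (Lemmas~\ref{lem:JN} and~\ref{lem:rate}). Lemma~\ref{lem:light} combines the two.

\begin{lemma}\label{lem:support}
The following hold for every outcome of the random choices.
\begin{enumerate}
\item[(a)] The output of $\Clear(U,P)$ supports a pinned function $f$ on $U$ with $f\le\tau+13\mu(U)$. All windows lie within distance $1+800\mu(U)$ of the range of indices of $P$. Windows of free jobs have length at most $12\mu(U)$.
\item[(b)] The output of $\Delay(U,P,a,R)$ supports a pinned function $f$ on $U^R$ such that $f(v)\ge\tau(v)+R$ whenever $\dist(v,P)=51R$. All windows lie in $[a-60R,a+60R]$. Windows of free jobs have length at most $R/6$.
\end{enumerate}
\end{lemma}
\begin{proof}
We show that each part holds for a call if the other part holds for the calls it makes. The lemma then follows by induction on the recursion. Fix services for all the jobs.

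(a) On a tooth that forms a fixed job, let $f=\tau$. Now take a maximal dense interval $J=\{a,\dots,a+\delta-1\}$. Let $g$ be the service of its free job, and let $f'$ be the function given by (b) with $R=13\delta$. On $U[J]$, let $f=\min\{f',g\}$.

Suppose that $uv$ is an edge of $U[J]$ and $f'$ is defined at $u$ but not at $v$. Then $u$ is at distance $51R$ from the spine, so $f'(u)\ge a+13\delta>g(v)=f(v)$. By Lemma~\ref{lem:glue}, $f$ is Lipschitz on $U[J]$. It is pinned there, because $f'$ is pinned and $g\ge a+\delta>\tau$. Moreover,
\[
f\le g<a+13\delta\le\tau+13\mu(U).
\]
Edges between different teeth are spine edges, and $f=\tau$ on the spine. So $f$ is Lipschitz on $U$.

By (b), all the windows created for $J$ lie in $J^*$, and the free ones have length at most $12\delta$. The claims about windows follow, since $J$ contains an index of $P$ and $\delta\le\mu(U)$.

(b) Let $Q$ have level $j$ and $Y_Q\ne\emptyset$. By~\eqref{eq:size},
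\[
13\mu(Y_Q)\le b_j,\qquad 1+800\mu(Y_Q)\le2R,\qquad 12\mu(Y_Q)\le R/6 .
\]
The last two inequalities, with (a) and Lemma~\ref{lem:structure}(\ref{s:comb}), give the claims about windows. By (a) and the first inequality, the translated jobs for $Q$ support a function $f_Q$ on $Y_Q$ such that, for every spine vertex $u$ of $Y_Q$,
\[
f_Q(u)=\lambda(u)\qquad\text{and}\qquad\lambda(u)\le f_Q(v)\le\lambda(u)+b_j\quad\text{for all $v$ assigned to $u$.}
\]
Let $f$ be the pointwise maximum of $\varphi$ and all the $f_Q$. By Lemma~\ref{lem:structure}(\ref{s:max}), every $v\in X$ has a path $Q$ with $f_Q(v)\ge\varphi(v)$. So $f=\max_Qf_Q$, and $f$ is drawn from the services. A vertex of $P$ lies in no $Y_Q$ other than $Y_P$, so $f=\tau$ on $P$. The lower bounds on $f$ follow from $f\ge\varphi$ and Lemma~\ref{lem:structure}(\ref{s:phi}).

It remains to check the condition of Lemma~\ref{lem:glue}. The function $\varphi$ is defined on all of $X$. Take an edge $vv'$ with $v\in Y_Q$ and $v'\in X\setminus Y_Q$. If $v'$ is the parent of $v$, then $v$ is the top spine vertex of $Y_Q$, and
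\[
f_Q(v)=\lambda(v)\le\varphi(v)\le\varphi(v')+1\le f(v')+1 .
\]
If $v'$ is a child of $v$, then Lemma~\ref{lem:structure}(\ref{s:exit}) gives $f_Q(v)<\varphi(v')\le f(v')$. So $f$ is Lipschitz.
\end{proof}

The recursion can produce logarithmically many nested dense intervals around one point of a spine. The next lemma shows that such points are exponentially rare.

\begin{lemma}\label{lem:JN}
Let $\I$ be a finite set of dyadic intervals. Suppose that, for every $J\in\I$, the members of $\I$ contained in $J$ (including $J$) have total length at most $2|J|$. Let $z=e^{2\theta}-1$. Then
\[
\int_{\mathbb R}\Bigl(\prod_{J\in\I}\bigl(1+z\one_{J^*}(t)\bigr)-1\Bigr)dt\le\frac16\sum_{J\in\I}|J| .
\]
\end{lemma}
\begin{proof}
Let $\kappa=1560$, so that $J^*$ has length $\kappa|J|$ and $z\le1/(12\kappa)$. List the intervals as $J_1,\dots,J_m$ by nondecreasing length. For $1\le k\le m+1$, put $\Pi_k=\prod_{i<k}(1+z\one_{J_i^*})$. Telescoping gives
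\begin{equation}\label{eq:tele}
\Pi_k=1+z\sum_{i<k}\one_{J_i^*}\Pi_i .
\end{equation}
We show by induction that $\int_{J_k^*}\Pi_k\le2\kappa|J_k|$ for $k\le m$.

Consider the intervals $J_i$ with $i<k$ such that $J_i^*$ meets $J_k^*$. They all lie in a range of at most $3\kappa|J_k|$ consecutive integers. The maximal ones among them are disjoint, so by assumption their total length, counting all of them, is at most $6\kappa|J_k|$. By~\eqref{eq:tele} and the induction hypothesis,
\[
\int_{J_k^*}\Pi_k\le\kappa|J_k|+z\cdot2\kappa\cdot6\kappa|J_k|\le2\kappa|J_k| .
\]
Finally, \eqref{eq:tele} with $k=m+1$ gives $\int(\Pi_{m+1}-1)\le2z\kappa\sum_i|J_i|\le\frac16\sum_i|J_i|$.
\end{proof}

Part (a) of the next lemma is the refined guarantee for a single path. Part (b) shows that it survives the sum over all levels of the decomposition.

\begin{lemma}\label{lem:rate}\leavevmode
\begin{enumerate}
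\item[(a)] The output $\J$ of $\Clear(U,P)$ satisfies $I(\J)\le2\mu(U)$.
\item[(b)] The family $\J$ of off-spine jobs of $\Delay(U,P,a,R)$ satisfies $Z_\J(t)\le e^\theta$ for all $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
We again use induction on the recursion. For each call, we assume the lemma for all calls below it.

(a) For each maximal dense interval $J$, the call to $\Delay$ in turn calls $\Clear$ on the spine $P\cap U[J]$, with the same indices and no translation. Follow this chain of calls to its end, and call them, together with the original call, the \emph{spine calls}. Their inputs depend on cuts but not on jitters, so they are deterministic.

Let $\I$ be the set of maximal dense intervals of all the spine calls. By~\eqref{eq:shrink}, the intervals found in the spine call directly below $J$ have total length at most $|J|/2$. They are dyadic and meet $J$, so they are contained in $J$. Therefore $\I$ satisfies the assumption of Lemma~\ref{lem:JN}, and $\sum_{J\in\I}|J|\le2\mu(U)$.

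The output $\J$ consists of the following parts.
\begin{itemize}
\item The fixed jobs output directly by the spine calls. There is exactly one for each index $i$ of $P$. It has time $i$, and it consists of at most $\Lambda D$ vertices of the tooth $U[\{i\}]$. So their total rate $r_0$ satisfies $r_0\le1$ and $\int r_0\le\mu(U)$.
\item For each $J\in\I$, one free job, of rate at most $1$, and the off-spine jobs of one call to $\Delay$. By Lemma~\ref{lem:support}, all their windows lie in $J^*$. The off-spine families for different $J$ are independent.
\end{itemize}
Applying (b) to each off-spine family gives $Z_\J\le e^{\theta r_0}\Pi$, where $\Pi=\prod_{J\in\I}(1+z\one_{J^*})$ and $1+z=e^{2\theta}$. Hence
\[
Z_\J-1\le(e^{\theta r_0}-1)+e^\theta(\Pi-1)\le r_0+2(\Pi-1).
\]
By Lemma~\ref{lem:JN}, $I(\J)\le\mu(U)+2\cdot\frac16\cdot2\mu(U)\le2\mu(U)$.

(b) For a path $Q\ne P$, let $\J_Q$ be the family of jobs output for the paths contained in $X_Q$, computed with the jitters of all paths above $Q$ set to $0$. It can be described recursively. Take the output of $\Clear$ on $Y_Q$ under a deterministic translation (or nothing, if $Y_Q$ is empty). Add the families $\J_{Q'}$ of the children $Q'$ of $Q$. Translate the union by $-s_Q$. All these ingredients are independent.

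Put $\sigma_j=8000\,(2/3)^j/\Lambda$. Then $\sum_{j\ge0}\sigma_j=24000/\Lambda\le\theta$. We prove, by induction on decreasing level $j\ge1$, that every path $Q$ of level $j$ satisfies
\begin{equation}\label{eq:IQ}
I(\J_Q)\le2\exp\Bigl(\sum_{i\ge j}\sigma_i\Bigr)\sum_{Q''\subseteq X_Q}\mu(Y_{Q''}).
\end{equation}
By Lemma~\ref{lem:cuts}, inequality~\eqref{eq:IQ} implies $I(\J_Q)\le28\mu(X_Q)$.

Let $Q$ have level $j\ge0$, and assume~\eqref{eq:IQ} for its children $Q'$. Each jitter $s_{Q'}$ is uniform in an interval of length $b_{j+1}$, and the sets $X_{Q'}$ are disjoint subsets of $X_Q$. So~\eqref{eq:avg} and~\eqref{eq:size} give, for every $t$,
\begin{equation}\label{eq:children}
\sum_{Q'}\bigl(Z_{\J_{Q'}}(t)-1\bigr)\le\frac{28\mu(X_Q)}{b_{j+1}}\le\frac{28\cdot212\cdot2^{-j}}{\Lambda\,(3/4)^{j+1}}\le\sigma_j .
\end{equation}
For nonnegative numbers $y_0,y_1,\dots$ with $\sum_{i\ge1}y_i\le\sigma$, telescoping gives
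\[
\prod_{i\ge0}(1+y_i)-1\le e^\sigma\sum_{i\ge0}y_i .
\]
Suppose $j\ge1$. Apply this at each time $t$, with $y_0$ coming from the call to $\Clear$ on $Y_Q$ and the other $y_i$ from the children. Then integrate over $t$. Translating by $-s_Q$ does not change the integral, by~\eqref{eq:avg}. Using (a), we get
\[
I(\J_Q)\le e^{\sigma_j}\Bigl(2\mu(Y_Q)+\sum_{Q'}I(\J_{Q'})\Bigr),
\]
which proves~\eqref{eq:IQ} for $Q$.

Finally, the off-spine jobs are the union of the independent families $\J_{Q'}$ over the children $Q'$ of $P$. By~\eqref{eq:children} with $j=0$, we have $Z_\J(t)\le e^{\sigma_0}\le e^\theta$.
\end{proof}

\begin{lemma}\label{lem:light}
Let $C$, $c$ and $R$ be as in Definition~\ref{def:wave}, and give $c$ the index $0$. Then the output of $\Delay(C,\{c\},0,R)$ is a light wave for $(C,c,R)$.
\end{lemma}
\begin{proof}
Here $\tau=0$ everywhere, so Lemma~\ref{lem:support}(b) says that the output is a wave. It is the union of two independent families: the off-spine jobs, and the output $\J_0$ of $\Clear(Y_P,P)$ for $P=\{c\}$. By Lemma~\ref{lem:rate}, its function $Z$ satisfies $Z(t)\le e^\theta Z_{\J_0}(t)$ for all $t$. By Lemma~\ref{lem:rate} and~\eqref{eq:ball}, we also have $I(\J_0)\le2\mu(Y_P)\le212R/\Lambda$. Now average over a translation from an interval of length $R/3$. By~\eqref{eq:avg}, the result is at most $e^\theta(1+636/\Lambda)\le e^{2\theta}$ at every time.
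\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Lower Bound for Trees}\label{sec:lb}
The following result is due to Chv\'atalov\'a~\cite{Chv80} and to Chung and Seymour~\cite{CS89}, with a better constant. We include a proof for completeness.

\begin{proposition}
There are arbitrarily large $n$-vertex trees with local density at most $16$ and bandwidth $\Omega(\log n)$.
\end{proposition}
\begin{proof}
Let $T_0$ be a single vertex. The tree $T_k$ has a root, joined to the roots of three copies of $T_{k-1}$ by three paths of $4^k$ edges each. By induction, $T_k$ has at most $12\cdot4^k$ edges.

Consider a ball of radius $r\ge1$, and let $i$ be the largest integer with $4^i\le2r$. If $i\ge k$, the whole tree has at most $24r$ edges. Otherwise, $T_k$ consists of copies of $T_i$ and of branching vertices, joined by paths with more than $2r$ edges. The ball contains none of these long paths entirely. So it meets at most one of the copies or branching vertices. It also meets at most four long paths, each in at most $2r$ edges. Hence it spans at most $24r+8r$ edges, and $D(T_k)\le16$.

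Next we show that, for $k\ge1$, every layout of $T_k$ has a gap between consecutive positions that is crossed by at least $k$ edges. This is clear for $k=1$. For $k>1$, the path in $T_k$ between the first and last vertices of the layout crosses every gap. It avoids one of the three copies of $T_{k-1}$. By induction, some gap is crossed by $k-1$ edges of that copy, and the path supplies one more.

In a layout of bandwidth $b$, the edges crossing a gap form a forest on at most $2b$ vertices. Therefore $k\le2b-1$. Since $n\le12\cdot4^k+1$, we get $b=\Omega(\log n)$.
\end{proof}

\end{document}
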